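\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Isometric isotropic embeddings]{Isometric isotropic embeddings in complex Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every closed Riemannian surface, orientable or not, has a smooth isometric embedding in $\C^3$ on which the Kaehler form vanishes. This dimension is optimal. The embeddings lift to horizontal ones in the seven-dimensional Heisenberg group, and they approximate uniformly every strictly short embedding that admits such a lift. For closed Riemannian $n$-manifolds we determine the least complex dimension of the target up to an error of $n+1$. It grows like $n^2/4$, half of what is needed if one works inside a real subspace.
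\end{abstract}

\maketitle

\section{Introduction}

An {\em isometric isotropic immersion} of a Riemannian manifold $(M^n,g)$ in complex Euclidean space is a map $F:M\rightarrow\C^N$ that solves
\begin{equation}\label{problem}
\langle dF,dF\rangle=g,\qquad F^*\omega=0,
\end{equation}
where $\omega$ is the Kaehler form. The second equation forces $N\geq n$, and for $N=n$ the immersion is called {\em Lagrangian}.

The Lagrangian case of (\ref{problem}) is very restrictive. J.D.\ Moore and J.-M.\ Morvan proved in \cite{MM} that it can be solved locally for analytic surfaces, and they gave three-dimensional metrics for which it has no local solution. There are global obstructions too; B.-Y.\ Chen surveys them in \cite{Ch}. For instance, the round two-sphere is not a Lagrangian surface of $\C^2$. This raises the isotropic form of the isometric embedding problem: {\em find the least integer $N(n)$ such that every closed Riemannian $n$-manifold has a smooth isometric isotropic embedding in $\C^{N(n)}$.}

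Since $\R^N\subset\C^N$ is isotropic, the theorem of J.\ Nash \cite{N2} shows that $N(n)$ is finite. All the bounds that we know of come from this inclusion. The work of M.\ Gromov \cite{Gr} and M.\ G\"unther \cite{Gu} gives $N(n)\leq n^2/2+O(n)$. For closed surfaces, Gromov's embeddings in $\R^5$ \cite{Gr} give $N(2)\leq5$, and the immersions in $\R^4$ recently obtained by OpenAI \cite{O} give immersed solutions in $\C^4$. This route cannot reach $\C^3$, because a closed surface in $\R^3$ has points of positive curvature. In class $C^1$ the situation is much more flexible, as Nash \cite{N1} and N.H.\ Kuiper \cite{Ku} discovered; G.\ D'Ambra and A.\ Loi proved a symplectic version of their theorem in \cite{DL}.

In this paper we solve the problem for surfaces and find the leading term of the answer in general (see Corollary \ref{cor}):
\[
N(2)=3,\qquad
\left\lceil\frac{n^2+3n-2}{4}\right\rceil\leq N(n)\leq\left\lceil\frac{n^2+3n-2}{4}\right\rceil+n+1 .
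\]

In Section 2 we fix the notation and prove the lower bounds, which are elementary.

In Section 3 we construct approximate solutions of (\ref{problem}) with very large second fundamental form. We first approximate the metric uniformly by corrugations of Nash--Kuiper type. Then we add a sequence of small, rapidly traversed circles. Such circles are the spirals of \cite{N1}, and they are a classical way of creating large normal curvature (see \cite{GR}). Here the plane of each circle turns together with the earlier circles and stays orthogonal to their curvature vectors. Two circles then fit in the normal space of an isotropic surface in $\C^3$, and in general each new circle costs only one real dimension.

In Section 4 we correct these approximate solutions to exact ones. This gives our main result, Theorem \ref{main}, a smooth Nash--Kuiper theorem for (\ref{problem}). We use no right inverse of the linearized equations. We only solve them approximately for oscillating data, and we let the quadratic terms absorb the rest of the error. To our knowledge a correction scheme of this kind, for surfaces in $\R^4$, is due to \cite{O}. The repeated adjustment of amplitudes goes back to A.\ K\"all\'en \cite{Ka}, and the use of smoothing operators to \cite{N2}. We prove in full the version that we need, which includes the symplectic constraint and is uniform in the size of the curvature.

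We do not determine the exact value of $N(n)$ for $n\geq3$. Nor does our method apply when $N=n$, so it does not decide D.\ Brander's question \cite{B} of whether hyperbolic $n$-space has a Lagrangian isometric immersion in $\C^n$.

\section{Preliminaries}

\subsection{Isotropic submanifolds in complex Euclidean space}

We regard $\C^N$ as $\R^{2N}$, with Euclidean metric $\langle\,,\rangle$ and complex structure $J$. The Kaehler form is $\omega=\langle J\cdot,\cdot\rangle$, and $\alpha=\frac12\omega(z,dz)$ satisfies $d\alpha=\omega$. Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $n\geq2$, all objects are of class $C^\infty$, and products of 1-forms are symmetric products. We write $g_F=\langle dF,dF\rangle$. For any maps $F,V:M\rightarrow\C^N$ we have
\begin{equation}\label{var}
\begin{aligned}
g_{F+V}&=g_F+2\langle dF,dV\rangle+\langle dV,dV\rangle,\\
(F+V)^*\alpha&=F^*\alpha+\omega(V,dF)+\tfrac12\omega(V,dV)+\tfrac12d\big(\omega(F,V)\big).
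\end{aligned}
\end{equation}
An isotropic immersion $F$ gives an orthogonal splitting
\[
M\times\C^N=dF(TM)\oplus JdF(TM)\oplus\mathcal E,
\]
where $\mathcal E$ is a complex vector bundle of rank $N-n$.

\begin{definition}
An immersion $F:M\rightarrow\C^N$ is called exact if $F^*\alpha=df$ for some function $f$, and strictly short if $g-g_F$ is positive definite.
\end{definition}

Exact immersions are isotropic. They are the projections of the horizontal immersions $(F,f)$ in the Heisenberg group $\C^N\times\R$, whose horizontal distribution $\ker(dt-\alpha)$ carries the metric lifted from $\C^N$.

Let $\nabla$ be the Levi-Civita connection of $g$. For a tensor field $u$ and $\lambda\geq1$ we put
\[
[u]_{m,\lambda}=\max_{0\leq j\leq m}\lambda^{-j}\sup|\nabla^ju|,\qquad \|u\|_m=[u]_{m,1}.
\]
Notice that $[uv]_{m,\lambda}\leq C_m[u]_{m,\lambda}[v]_{m,\lambda}$, with $C_m$ independent of $\lambda$.

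\subsection{Obstructions to isometric isotropic immersions}

The first part of the next result is well known (see \cite{Ch}). The second is the usual count of jets (compare \cite{GR} and \cite{MM}).

\begin{proposition}\label{lower}
\begin{enumerate}
\item The round two-sphere has no isometric isotropic immersion in $\C^2$.
\item If $4N<n^2+3n-2$, every $n$-manifold carries a metric with no isometric isotropic immersion in $\C^N$.
\end{enumerate}
\end{proposition}

\begin{proof}
On a Lagrangian two-sphere the Lagrangian angle is a real function, and $J$ maps its gradient to the mean curvature vector. So this vector vanishes at some point, where the Gauss curvature is nonpositive. This proves part 1.

After a unitary motion, a germ of isotropic immersion has the form $(x+Jy,w)\in\C^n\times\C^{N-n}$, where $x$ is a local diffeomorphism to $\R^n$. Isotropy means that $\sum y_a\,dx_a=w^*\alpha+df$ for some function $f$. Hence the $k$-jet of the induced metric is a smooth function of the $(k+2)$-jets of the $2N-n+1$ real functions $x,w,f$. The hypothesis says that $2N-n+1<n(n+1)/2$, so for large $k$
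\[
(2N-n+1)\binom{n+k+2}{n}<\frac{n(n+1)}2\binom{n+k}{n}.
\]
Thus the $k$-jets of metrics so obtained form a null set, which proves part 2.
\end{proof}

\subsection{Examples of strictly short exact embeddings}\label{examples}

Any exact embedding becomes strictly short after a suitable dilation. If $N\geq2n$, Whitney's theorem gives an embedding in $\R^N$, and this is exact.

Every closed surface also has an exact embedding in $\C^3$. Take a self-transverse immersion $x:M\rightarrow\R^3$. The pairs $(p,p')$ of distinct points with $x(p)=x(p')$ form a compact curve $\Delta$. The immersion $x+Jy$ is exact whenever $y$ belongs to the vector space $\mathcal Y$ of maps $M\rightarrow\R^3$ with $\langle y,dx\rangle$ exact. By restricting gradients of bump functions of $\R^3$ to one sheet, we get elements of $\mathcal Y$ supported near a given point and with any given value there. So there is a finite-dimensional subspace of $\mathcal Y$ on which $y\mapsto y(p)-y(p')$ is onto $\R^3$ for all $(p,p')\in\Delta$. Since $\dim\Delta<3$, the map $x+Jy$ is injective for almost every $y$ in that subspace.

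\section{Construction of approximate isometric isotropic embeddings}

We begin with a variant of Nash's decomposition of a metric. An open subset $\mathcal G$ of the bundle of tangent hyperplanes of $M$ will be called {\em thick} if it is dense in every fibre.

\begin{lemma}\label{dec}
Let $\mathcal G$ be thick. There are finitely many functions $\chi_i,\psi_i$ on $M$ and fibrewise linear functions $\Gamma_i$ on $S^2T^*M$ such that
\[
T=\sum_i\chi_i^2\,\Gamma_i(T)\,d\psi_i^2\qquad\text{for all }T\in S^2T^*M.
\]
Moreover, the support of $\chi_i$ lies in a chart, and on it $d\psi_i\neq0$, $\ker d\psi_i\in\mathcal G$ and $\Gamma_i(g)>0$.
\end{lemma}

\begin{proof}
Fix $p\in M$. The squares of the covectors $dx_a$ and $dx_a+dx_b$, $a<b$, form a basis of $S^2T_p^*M$ with positive definite sum. After a linear change this sum is $g_p$. A small perturbation puts the kernels of the covectors in $\mathcal G$, keeps their squares a basis, and keeps the coefficients of $g_p$ positive. Extend the covectors to differentials of functions. The same properties hold near $p$, and there we let the $\Gamma_i$ be the dual basis. We finish with a partition of unity made of squares.
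\end{proof}

\begin{lemma}\label{nash}
Let $F:M\rightarrow\C^N$ be an exact embedding, $g_*$ a metric with $g_*>g_F$, and $\varepsilon>0$. There is an exact embedding $F_0$ with $\|F_0-F\|_0<\varepsilon$ and $\|g_{F_0}-g_*\|_0<\varepsilon$.
\end{lemma}

\begin{proof}
By Lemma \ref{dec}, applied to the metric $g_*-g_F$, it is enough to add to $g_F$ one term $b^2d\psi^2$ with arbitrarily small errors. Here $b$ is supported in a chart and $d\psi\neq0$ on its support. In this proof gradients and lengths refer to $g_F$.

The map $\Psi_0(p,\xi)=F(p)+JdF(\xi^\sharp)$ embeds a neighbourhood of the zero section of $T^*M$. By (\ref{var}) and isotropy, $\Psi_0^*\alpha=-\vartheta+O(|\xi|^2)$ modulo exact forms, where $\vartheta$ is the tautological form. Moser's argument, whose vector field is here $O(|\xi|^2)$, gives an embedding $\Psi=\Psi_0+O(|\xi|^2)$ of a disc bundle with $\Psi^*\omega=-d\vartheta$. The closed form $\Psi^*\alpha+\vartheta$ is exact on the zero section, hence exact. So $\Psi\circ du$ is an exact embedding for every function $u$ with small differential.

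Put $X=\nabla\psi/|\nabla\psi|^2$ and $L=(1+b^2/|X|^2)^{1/2}$. Let $\Lambda(t)$ be the mean of $(1+t\cos^2s)^{1/2}$ over a period in $s$. It is smooth and unbounded for $t>-1$, with $\Lambda'>0$ and $\Lambda(0)=1$. So $\Lambda(c^2)=L$ for a function $c$ that is $b$ times a smooth positive function. Taking $u=-\lambda^{-2}c|X|^2\cos\lambda\psi$ and $G=\Psi\circ du$, we obtain for large $\lambda$
\[
g_G=g_F+c^2|X|^2\cos^2(\lambda\psi)\,d\psi^2+O(1/\lambda).
\]
Define a function $w(p,s)$, periodic in $s$, by $w(p,0)=0$ and $1+w_s=(1+c^2\cos^2s)^{1/2}/L$. In the chart set $\Phi(p)=p+\lambda^{-1}w(p,\lambda\psi(p))X(p)$, and extend $\Phi$ by the identity. Then $d\Phi=I+w_sX\otimes d\psi+O(1/\lambda)$ has bounded inverse. Being homotopic to the identity, $\Phi$ is a diffeomorphism. Moreover $\Phi^*(g_F+b^2d\psi^2)=g_G+O(1/\lambda)$. Hence $G\circ\Phi^{-1}$ has the required properties when $\lambda$ is large.
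\end{proof}

We now describe the circles that will be added to $F_0$. Fix functions $\phi_1,\dots,\phi_\ell$ and $a_1,\dots,a_\ell$ on $M$. Let $s_1,\dots,s_\ell$ be angular variables, and write $\partial_j=\partial/\partial s_j$.

\begin{definition}\label{circles}
A system of circles along an isotropic immersion $F_0$ consists of maps $\nu_j(p,s_1,\dots,s_j)\in\C^N$ and functions $c_j(p,s_1,\dots,s_j)$, $1\leq j\leq\ell$, defined for $p$ near the support of $a_j$. They must be trigonometric polynomials of degree at most one in each angle, and satisfy:
\begin{itemize}
\item[(i)] $|\nu_j|=|\partial_j\nu_j|=1$, $\partial_j^2\nu_j=-\nu_j$ and $\partial_j^2c_j=-c_j$;
\item[(ii)] $\langle\nu_j,dF_0\rangle=0$ and $\omega(\nu_j,dF_0)=c_j\,d\phi_j$;
\item[(iii)] $a_ia_j\langle\nu_i,\nu_j\rangle=0$ for $i\neq j$.
\end{itemize}
Its curvature form is $B_0(p,s)=-\sum_ja_j\nu_j\,d\phi_j^2$.
\end{definition}

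Given $0<\tau<1$, we put
\[
\rho_j=\tau^{3^{\ell-j}},\qquad \mu_j=\rho_1\cdots\rho_j,\qquad \mu=\mu_\ell .
\]
These numbers satisfy
\begin{equation}\label{rho}
\mu_j\leq\mu_1=\rho_1\leq\dots\leq\rho_\ell=\tau,\qquad \mu_j^2\rho_j=\tau\mu^2 .
\end{equation}
For $\kappa\geq1$ and a tensor $u(p,s)$, we denote by $u^\kappa$ the tensor on $M$ obtained by substituting $s_j=\kappa\phi_j(p)/\mu_j$.

\begin{proposition}\label{twist}
Let $F_0$ be an exact immersion with $g/2\leq g_{F_0}\leq2g$, and let $(\nu_j,c_j)$ be a system of circles along it with $|c_j|\leq K_0$. Let $\tau$ be small. For each $\kappa\geq1$ there are $F:M\rightarrow\C^N$ and $f:M\rightarrow\R$ such that $\|F-F_0\|_0\rightarrow0$ as $\kappa\rightarrow\infty$, and
\begin{gather*}
dF=dF_0+O(\tau),\qquad \kappa^{-1}\nabla dF=B_0^\kappa+O(\tau)=O(1),\\
g_F=g_{F_0}+\sum_j\mu_j^2a_j^2\,d\phi_j^2+O(\tau\mu^2),\qquad \kappa\,(df-F^*\alpha)=O(\tau\mu^2).
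\end{gather*}
Here $u=O(t)$ means that $\limsup_{\kappa\rightarrow\infty}[u]_{m,\kappa/\mu}\leq C_mt$ for every $m$. The constants $C_m$ and the smallness required of $\tau$ depend only on $g$, the $\phi_j$, the $a_j$ and $K_0$. In particular, they do not depend on $F_0$.
\end{proposition}

\begin{proof}
Consider the operator $D=\sum_j\mu_j^{-1}d\phi_j\otimes\partial_j$. We have
\begin{equation}\label{fast}
\kappa^{-1}\nabla(u^\kappa)=(Du)^\kappa+\kappa^{-1}(\nabla u)^\kappa .
\end{equation}
For fixed $u$, the last term tends to zero in every norm $[\,\cdot\,]_{m,\kappa/\mu}$; we call such terms negligible. We write $u(p,s)=O(t)$ when $u$ and each of its derivatives {\em with respect to $s$} are bounded by $t$ times constants of the kind allowed in the statement. Since $\mu\leq\mu_j$, (\ref{fast}) shows that then $u^\kappa=O(t)$. Thus derivatives with respect to $p$ will not enter the constants. By Definition \ref{circles}, $\nu_j$ and $c_j$ are $O(1)$.

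Starting from $A_0=dF_0$, define recursively
\[
W_j=\mu_j^2a_j\,\pi_{j-1}\nu_j,\qquad A_j=A_{j-1}+DW_j,
\]
where $\pi_{j-1}$ is the orthogonal projection onto the orthogonal complement of the image of $A_{j-1}$. Observe that $\pi_{j-1}$ involves only the angles $s_1,\dots,s_{j-1}$. By induction, $A_{j-1}=A_0+O(\mu_1)$ is injective and $\pi_{j-1}\nu_j=\nu_j+O(\mu_1)$. Using (\ref{rho}), we get
\begin{equation}\label{W}
\begin{gathered}
W_j=\mu_j^2\big(a_j\nu_j+O(\rho_j)\big),\qquad
DW_j=\mu_j\big(a_j\partial_j\nu_j\,d\phi_j+O(\rho_j)\big),\\
D^2W_j=-a_j\nu_j\,d\phi_j^2+O(\rho_j).
\end{gathered}
\end{equation}
Let $F_j=F_{j-1}+\kappa^{-1}W_j^\kappa$ and $F=F_\ell$. Up to negligible terms, $dF_j=A_j^\kappa$ and $\kappa^{-1}\nabla dF=\sum_j(D^2W_j)^\kappa$. This gives the first two estimates.

Applying $D$ to $\langle W_j,A_{j-1}\rangle=0$, and using (\ref{W}) and (iii), we find
\[
\langle A_{j-1},DW_j\rangle=-\sum_{i<j}\langle D^2W_i,W_j\rangle=O(\mu_j^2\rho_j).
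\]
Therefore $\langle A_j,A_j\rangle=\langle A_{j-1},A_{j-1}\rangle+\mu_j^2a_j^2d\phi_j^2+O(\mu_j^2\rho_j)$. The third estimate follows from (\ref{rho}).

Finally, by (\ref{var}), modulo exact and negligible forms $\kappa(F_j^*\alpha-F_{j-1}^*\alpha)$ equals $\Theta_j^\kappa$, where
\[
\begin{aligned}
\Theta_j&=\omega(W_j,A_{j-1})+\tfrac12\omega(W_j,DW_j)\\
&=\mu_j^2a_jc_j\,d\phi_j+O(\mu_j^2\rho_j)=-D(\mu_j^3a_j\partial_jc_j)+O(\mu_j^2\rho_j).
\end{aligned}
\]
By (\ref{fast}), the term with $D$ contributes an exact form and a negligible one. As $F_0$ is exact, the last estimate follows.
\end{proof}

We need the curvature form to be nondegenerate along sufficiently many hyperplanes.

\begin{definition}\label{regular}
Let $A:T_pM\rightarrow\C^N$ and $B:S^2T_pM\rightarrow\C^N$ be linear, and let $H\subset T_pM$ be a hyperplane. We say that $(A,B)$ is $K$-regular at $H$ if the maps
\begin{align*}
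T_pM\oplus T_pM\ni(X,Y)&\longmapsto AX+JAY,\\
T_pM\oplus H\oplus S^2H\ni(X,Y,Z)&\longmapsto AX+JAY+BZ
\end{align*}
send unit vectors to vectors of length at least $1/K$.
\end{definition}

\begin{lemma}\label{exist}
Assume that
\begin{equation}\label{dims}
(n,N)=(2,3)\qquad\text{or}\qquad 4N\geq n^2+7n+2 .
\end{equation}
There are functions $\phi_j,a_j$ and a thick set $\mathcal G$ with the following property. For each compact $\mathcal K\subset\mathcal G$ there are $K_0,\varepsilon_0>0$ such that every isotropic immersion $F_0:M\rightarrow\C^N$ with $\|g_{F_0}-g\|_0\leq\varepsilon_0$ has a system of circles with $|c_j|\leq K_0$ for which $(dF_0,B_0)$ is $K_0$-regular at every $H\in\mathcal K$, for all values of the angles.
\end{lemma}

\begin{proof}
The condition on the first map in Definition \ref{regular} is clear from isotropy. For the second we distinguish two cases.

{\bf Case (i):} $(n,N)=(2,3)$. We take $\ell=2$. Let $\phi_2$ be a Morse function. Let $\Omega$ be a union of disjoint closed coordinate discs centred at its critical points, and let $M'$ be the complement of smaller concentric open discs. Choose $\phi_1$ without critical points in $\Omega$. Choose $a_1$ and $a_2$, supported in the interiors of $\Omega$ and $M'$ respectively, with $a_1^2+a_2^2>0$.

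Given $F_0$, take a unit section $\zeta$ of the complex line bundle $\mathcal E$ over $\Omega$. Over $M'$ consider the oriented real bundle of rank three
\[
\mathcal E'=\R\,JdF_0(\operatorname{grad}\phi_2)\oplus\mathcal E,
\]
where the gradient refers to $g_{F_0}$. Since $S^2$ is simply connected, $\zeta$ extends from $\Omega\cap M'$ to a unit section of $\mathcal E'$. Its orthogonal complement in $\mathcal E'$ is an oriented plane bundle over a connected surface with nonempty boundary. So it has an orthonormal frame $\zeta_1,\zeta_2$. Let $R_s$ act as $\cos s+J\sin s$ on $\mathcal E$ and as the identity on $\mathcal E^\perp$. Then
\[
\nu_1=R_{s_1}\zeta,\qquad \nu_2=R_{s_1}(\cos s_2\,\zeta_1+\sin s_2\,\zeta_2)
\]
is a system of circles, with $c_1=0$ and $|c_2|\leq1/|\operatorname{grad}\phi_2|$.

Let $H$ be spanned by a $g_{F_0}$-unit vector $v$ and, over $M'$, let $\gamma$ be the angle between $H$ and $\ker d\phi_2$. The vectors $JdF_0(v)$ and $B_0(v,v)$ are normal to $F_0$. We have $\langle\nu_1,JdF_0(v)\rangle=0$ and $|\langle\nu_2,JdF_0(v)\rangle|\leq|\sin\gamma|$. So the squared distance from $B_0(v,v)$ to the line spanned by $JdF_0(v)$ is at least
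\begin{equation}\label{dist}
a_1^2\,d\phi_1(v)^4+a_2^2\,d\phi_2(v)^4\cos^2\gamma .
\end{equation}
Let $\mathcal G$ be the set where (\ref{dist}), computed with the metric $g$, is positive. It is open and omits finitely many lines at each point. If $\varepsilon_0$ is small, (\ref{dist}) has a positive lower bound on $\mathcal K$ that does not depend on $F_0$, as required.

{\bf Case (ii):} $4N\geq n^2+7n+2$. Put $d=n(n-1)/2$, $\ell=d+n$ and $a_j=1$. Let $\Sigma$ be the set of $\ell$-tuples of covectors $\xi_j$ of $\R^n$ such that the $\xi_j^2|_H$ do not span $S^2H^*$ for any hyperplane $H$. This set is algebraic and $GL_n$-invariant. Fix one $H$. For each tuple in $\Sigma$ there is a nonzero $Z\in S^2H$ with $Z(\xi_j,\xi_j)=0$ for all $j$. For fixed $Z$ this condition has codimension at least $\ell$, and $Z$ varies in a projective space of dimension $d-1$. So $\Sigma$ has codimension at least $n+1$. By Thom's transversality theorem, there are functions $\phi_1,\dots,\phi_\ell$ whose differentials avoid $\Sigma$ at every point. Let $\mathcal G$ be the open set of hyperplanes $H$ for which the $d\phi_j^2|_H$ span $S^2H^*$. In each fibre it is the complement of a proper algebraic set, so it is thick.

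Given $F_0$, the real rank of $\mathcal E$ is $2(N-n)\geq\ell+1+n$. Hence $\mathcal E$ has sections $\zeta_0,\dots,\zeta_\ell$ that are orthonormal over $\R$. Define
\[
\nu_1=\cos s_1\,\zeta_0+\sin s_1\,\zeta_1,\qquad
\nu_j=\cos s_j\,\partial_{j-1}\nu_{j-1}+\sin s_j\,\zeta_j .
\]
By induction, $\nu_1,\dots,\nu_j,\partial_j\nu_j$ is an orthonormal basis of the real span of $\zeta_0,\dots,\zeta_j$. So we have a system of circles with $c_j=0$. The three summands in Definition \ref{regular} are now mutually orthogonal, and $|B_0Z|^2=\sum_jZ(d\phi_j,d\phi_j)^2$. The compactness of $\mathcal K$ finishes the proof.
\end{proof}

\section{Existence of isometric isotropic embeddings}

\begin{theorem}\label{main}
Let $(M^n,g)$ be a closed Riemannian manifold, and assume that $(n,N)=(2,3)$ or that $4N\geq n^2+7n+2$. Then every strictly short exact embedding $F_*:M\rightarrow\C^N$ is a uniform limit of smooth exact isometric embeddings.
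\end{theorem}

The proof combines Section 3 with the following result. It is essential that its constants do not depend on $\kappa$ or $\lambda$.

\begin{proposition}\label{correct}
Let $\mathcal G$ be thick, and suppose that $k=2N-(2n-1)-n(n-1)/2$ is positive. There is a compact set $\mathcal K\subset\mathcal G$ such that, for every $K\geq1$, there are $c,\theta_*>0$ with the following property. Let $\lambda\geq\kappa\geq1$, $0<\theta\leq\theta_*$ and $\delta=\theta\kappa/\lambda$. Suppose that $F:M\rightarrow\C^N$ and $f:M\rightarrow\R$ satisfy:
\begin{itemize}
\item[(a)] $\|F\|_1\leq K$, and $(dF,\kappa^{-1}\nabla dF)$ is $K$-regular at every $H\in\mathcal K$;
\item[(b)] $[\nabla dF]_{48,\lambda}\leq K\kappa$;
\item[(c)] $[(1-\delta^2)g-g_F]_{48,\lambda}+\kappa\,[df-F^*\alpha]_{48,\lambda}\leq c\,\delta^2$.
\end{itemize}
Then there is a smooth exact isometric immersion $F_\infty$ with
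\[
\|F_\infty-F\|_0\leq2\theta^{1/4}/\lambda,\qquad \|F_\infty-F\|_1\leq2\theta^{1/4}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
In both cases of (\ref{dims}) we have $k>0$. Take $\phi_j$, $a_j$ and $\mathcal G$ from Lemma \ref{exist}, then $\mathcal K$ from Proposition \ref{correct}, and then $K_0$ and $\varepsilon_0\leq1/2$ from Lemma \ref{exist}. Consider any exact immersion $F_0$ with $\|F_0-F_*\|_0\leq1$ and $\|g_{F_0}-g\|_0\leq\varepsilon_0$. Apply Proposition \ref{twist} to it, and put $\lambda=\kappa/\mu$. For small $\tau$, the map $F$ satisfies (a) and (b) as soon as $\kappa$ is large, with a constant $K$ that depends neither on $F_0$ nor on $\tau$. This $K$ determines $c$ and $\theta_*$. We fix $\theta\leq\theta_*$ with $2\theta^{1/4}\leq1/8$. Notice that $\delta=\theta\mu$.

The metric
\[
g_*=(1-\theta^2\mu^2)g-\sum_j\mu_j^2a_j^2\,d\phi_j^2
\]
tends to $g$ as $\tau\rightarrow0$, so $g_*>g_{F_*}$ for small $\tau$. Given $0<\varepsilon<1$, Lemma \ref{nash} provides an exact embedding $F_0$ with $\|F_0-F_*\|_0<\varepsilon$ and $\|g_{F_0}-g_*\|_0<\tau\mu^2$. For small $\tau$ it is of the kind considered above. By Proposition \ref{twist}, the upper limit as $\kappa\rightarrow\infty$ of the left side of (c) is at most $C\tau\mu^2$, and that of $\|dF-dF_0\|_0$ is at most $C\tau$. Here $C$ is independent of $\tau$ and $F_0$. We fix $\tau$ so small that also $C\tau<\min\{c\,\theta^2,1/8\}$, and then we fix $F_0$.

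For all large $\kappa$, Proposition \ref{correct} now gives an exact isometric immersion $F_\infty$ with $\|dF_\infty-dF_0\|_0\leq1/4$. Moreover $\|F_\infty-F_0\|_0\rightarrow0$ as $\kappa\rightarrow\infty$. Since $g_{F_0}\geq g/2$, there is $r>0$ such that $|F_0(p)-F_0(p')|\geq\frac12d_g(p,p')$ whenever $d_g(p,p')\leq r$. So $F_\infty$ separates distinct points at distance at most $r$. For large $\kappa$ it separates the other pairs too, because $F_0$ is an embedding. Thus $F_\infty$ is an embedding, and $\|F_\infty-F_*\|_0<\varepsilon$ for large $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{correct}]
We first choose the phases. Take $\chi_i,\psi_i,\Gamma_i$ from Lemma \ref{dec}, and an orthonormal basis $(\epsilon_A)$ of $\R^{2N}$. Number the pairs $(i,A)$ by $\iota=1,2,\dots$, and put $\varphi_\iota=R^\iota\psi_i$ and $Z_\iota=\operatorname{supp}\chi_i$. By a {\em phase} we mean one of the functions $\varphi_\iota$ on $Z_\iota$, or one of the functions $\varphi_\iota+\varphi_{\iota'}$ and (for $\iota\neq\iota'$) $\varphi_\iota-\varphi_{\iota'}$ on $Z_\iota\cap Z_{\iota'}$. Since $\mathcal G$ is open, we can fix $R$ so large that every phase has nonzero differential, with kernel in $\mathcal G$, on its compact domain. Let $\mathcal K$ be the set of all these kernels. It contains a hyperplane at every point of $M$.

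Bold letters will denote pairs formed by a symmetric 2-tensor and a 1-form. The norm of a pair is the sum of the norms of its entries, and $\mathbf g=(g,0)$. Define
\begin{gather*}
\mathbf d=\big(g-g_F,\ \kappa(df-F^*\alpha)\big),\qquad
Q(V)=\big(\langle dV,dV\rangle,\ \tfrac\kappa2\omega(V,dV)\big),\\
L_F(V,v)=\big(2\langle dF,dV\rangle,\ \kappa(\omega(V,dF)-dv)\big).
\end{gather*}
By (\ref{var}), if we replace $(F,f)$ by $(F+V,\,f+v+\frac12\omega(F,V))$, the defect $\mathbf d$ becomes
\begin{equation}\label{update}
\mathbf d'=\mathbf d-L_F(V,v)-Q(V).
\end{equation}

From now on $u=O_\lambda(t)$ means that $[u]_{m,\lambda}\leq C_mt$ for all $m$. The constants may depend on $K$ and on the integers $r$ and $q$ below, but not on $F$, $\kappa$, $\lambda$, $\theta$ or $\eta$. A linear differential operator is called {\em $\lambda$-bounded} if it is a polynomial in $\lambda^{-1}\nabla$, of degree bounded in the same way, with coefficients $O_\lambda(1)$.

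For $H\in\mathcal K$ and $B=\kappa^{-1}\nabla dF$, consider the linear map
\[
\Xi(V)=\big(\langle V,dF\rangle,\ \omega(V,dF)|_H,\ \langle V,B\rangle|_H\big),\qquad V\in\R^{2N}.
\]
Up to a sign in the second entry, it is the transpose of the second map in Definition \ref{regular}. Under (a) it is therefore onto, with a bounded right inverse $\Xi^+=\Xi^T(\Xi\,\Xi^T)^{-1}$. Its kernel has dimension $k$, and we denote by $\Pi$ the orthogonal projection onto it. We complexify all bundles, including $\R^{2N}$, and extend all products bilinearly. The scalar $\mathrm i=\sqrt{-1}$ is unrelated to $J$.

\begin{lemma}\label{linear}
Let $\lambda\geq\kappa\geq1$, $0<\eta<1$, $\lambda'=\lambda/\eta$ and $r\in\mathbb N$. Suppose that $F$ satisfies {\rm (a)} with $3K$ in place of $K$, and that $\nabla dF=O_\lambda(\kappa)$. Let $\psi$ be a phase and $H=\ker d\psi$. There are $\lambda$-bounded operators $P_1,\dots,P_4$ with the following property. For every vector-valued function $U$ and every pair $\mathbf h$ supported in the domain of $\psi$, there are $V$ and $v$, supported in that domain, such that
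\begin{align*}
V&=e^{\mathrm i\lambda'\psi}\big(\Pi U+\eta P_1U+\kappa^{-1}P_2\mathbf h\big),\\
L_F(V,v)&=e^{\mathrm i\lambda'\psi}\big(\mathbf h+\eta^r(\kappa P_3U+P_4\mathbf h)\big).
\end{align*}
\end{lemma}

\noindent{\it Proof of Lemma \ref{linear}:}
The tensors $dF$, $B$, $\Xi^+$ and $\Pi$ are $O_\lambda(1)$. Write $\mathbf h=\kappa(h,\beta)$, and let $\nabla^s$ be the symmetrized covariant derivative. Given a pair $z=(\xi,w)$ formed by a 1-form and a function, put
\[
\widehat V=\Pi U+\Xi^+\Big(\frac\kappa\lambda\,\xi,\ (\lambda^{-1}dw+\beta)|_H,\ (\lambda^{-1}\nabla^s\xi-\tfrac12h)|_H\Big),
\]
and let $V=e^{\mathrm i\lambda'\psi}\widehat V$ and $v=\lambda^{-1}e^{\mathrm i\lambda'\psi}w$. We have $\langle dF,dV\rangle=\nabla^s\langle V,dF\rangle-\kappa\langle V,B\rangle$. Hence $\kappa^{-1}\big(e^{-\mathrm i\lambda'\psi}L_F(V,v)-\mathbf h\big)$ equals
\begin{equation}\label{res}
\eta^{-1}\sigma z+\big(2\lambda^{-1}\nabla^s\xi-2\langle\widehat V,B\rangle-h,\ \omega(\widehat V,dF)-\lambda^{-1}dw-\beta\big),
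\end{equation}
where $\sigma z=(2\mathrm i\,d\psi\,\xi,\,-\mathrm i\,w\,d\psi)$. The bundle map $\sigma$ is an isomorphism onto the pairs whose restriction to $H$ vanishes. By the definition of $\widehat V$, the second summand of (\ref{res}) is such a pair. Therefore (\ref{res}) has the form $\sigma\big(\eta^{-1}z-Pz-P'(U,h,\beta)\big)$, with $P$ and $P'$ $\lambda$-bounded. The choice
\[
z=\eta\sum_{j=0}^{r-1}(\eta P)^jP'(U,h,\beta)
\]
reduces it to $-\eta^r\sigma P^rP'(U,h,\beta)$. This proves Lemma \ref{linear}.

\vspace{0.2cm}

We next carry out one step of the iteration. The number $\kappa$ stays fixed. To $(F,f,\lambda,\theta)$ we attach $\delta=\theta\kappa/\lambda$, the pair $\mathbf e$ defined by $\mathbf d=\delta^2(\mathbf g+\mathbf e)$, and the numbers
\[
b_m=\kappa^{-1}[\nabla dF]_{m,\lambda},\qquad e_m=[\mathbf e]_{m,\lambda}.
\]

\begin{lemma}\label{step}
There is $c=c(K)\in(0,1)$ such that the following holds for every integer $q\geq24$ and every $\theta$ small enough in terms of $q$ and $K$. Put
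\[
\eta=\theta^{1/q},\qquad \lambda'=\lambda/\eta^2,\qquad \theta'=\theta^{5/4}.
\]
Suppose that $\lambda\geq\kappa\geq1$, that {\rm (a)} holds with $2K$ in place of $K$, that $b_1\leq2K$ and that $e_0\leq c$. Then there are $F'$ and $f'$ such that the quantities attached to $(F',f',\lambda',\theta')$ satisfy
\begin{align}
\|F'-F\|_m&\leq C_{q,m}\,\kappa\,\theta^{1/2}(\lambda')^{m-2}&&(m\geq0),\label{s1}\\
b_m'&\leq\max\{b_0,\eta^2b_m\}+C_{q,m}\,\theta^{1/2}&&(m\geq0),\label{s2}\\
e_m'&\leq C_{q,m}\,\theta^{1/4}(1+b_m+e_m)&&(m\geq2q).\label{s3}
\end{align}
\end{lemma}

\noindent{\it Proof of Lemma \ref{step}:}
We use the standard smoothing operators $S_t$, $t\geq1$, on tensors of a closed manifold (see \cite{N2}). For $i\leq j$ they satisfy
\[
\|S_tu\|_j\leq C_jt^{j-i}\|u\|_i,\qquad \|u-S_tu\|_i\leq C_jt^{i-j}\|u\|_j .
\]
Let $\bar\lambda=\lambda/\eta$, $\bar F=S_{\bar\lambda}F$ and $\bar{\mathbf e}=S_{\bar\lambda}\mathbf e$. Then $\|F-\bar F\|_1\leq C\eta$ and $\|F-\bar F\|_2\leq C\kappa\eta$, so $\bar F$ satisfies (a) with $3K$. Also $\nabla d\bar F=O_{\bar\lambda}(\kappa)$ and $\bar{\mathbf e}=O_{\bar\lambda}(1)$, and $\|\bar{\mathbf e}\|_0\leq Cc$ with $C$ independent of $q$. Moreover
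\begin{equation}\label{moll}
[d(F-\bar F)]_{m,\lambda'}\leq C_m\frac\kappa\lambda\,\eta^m(1+b_m),\qquad
[\mathbf e-\bar{\mathbf e}]_{m,\lambda'}\leq C_m\eta^me_m .
\end{equation}
We will apply Lemma \ref{linear} to $\bar F$ and $\bar\lambda$ with $r=2q$, so that $\eta^r=\theta^2$. It is convenient to put
\[
t=\delta\lambda'/\kappa=\theta\eta^{-2},\qquad \delta'=\theta'\kappa/\lambda'=\theta^{1/4}\eta^2\delta .
\]
Notice that $\theta\leq t\leq\theta^{1/2}$. The correction will be a sum $V=V_0+V_1+V_2$.

Let $T=O_{\bar\lambda}(1)$ be a real symmetric tensor so close to $g$ that $\Gamma_i(T)\geq\Gamma_i(g)/2$ on the support of each $\chi_i$. For $\iota=(i,A)$, apply Lemma \ref{linear} with the phase $\varphi_\iota$, with $\mathbf h=0$ and with
\[
U=\frac{\delta}{\lambda'}\,R^{-\iota}\chi_i\sqrt{2\Gamma_i(T)/k}\;\epsilon_A .
\]
Let $(V_1,v_1)$ be the real part of the sum of the resulting solutions. Then
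\begin{equation}\label{V1}
V_1=O_{\lambda'}(\delta/\lambda'),\qquad
L_{\bar F}(V_1,v_1)=O_{\lambda'}(\theta^2\kappa\delta/\lambda')=O_{\lambda'}(\theta\delta^2).
\end{equation}
We expand $Q(V_1)$ and collect its nonoscillating terms. Using $\sum_A|\Pi\epsilon_A|^2=k$, Lemma \ref{dec} and $\kappa/\lambda'\leq\eta$, we obtain
\begin{equation}\label{Q}
Q(V_1)=\delta^2\Big((T,0)+\eta\,\mathbf r(T)+{\rm Re}\sum_\psi e^{\mathrm i\lambda'\psi}\,\mathbf h_\psi\Big).
\end{equation}
Here $\psi$ runs over the phases $\varphi_\iota\pm\varphi_{\iota'}$, and $\mathbf h_\psi=O_{\bar\lambda}(1)$ is supported in the domain of $\psi$. The real pair $\mathbf r(T)$ is a quadratic expression in the images of the functions $\chi_i\sqrt{\Gamma_i(T)}$ under $\bar\lambda$-bounded operators. Consequently $\mathbf r(T)=O_{\bar\lambda}(1)$. Likewise, if two such tensors satisfy $T-T'=O_{\bar\lambda}(\eta^j)$, then $\mathbf r(T)-\mathbf r(T')=O_{\bar\lambda}(\eta^j)$.

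By the first condition in Definition \ref{regular}, there is a bundle map $P_0=O_{\bar\lambda}(1)$ with $\langle P_0\beta,d\bar F\rangle=0$ and $\omega(P_0\beta,d\bar F)=\beta$ for every 1-form $\beta$. For $V_0=\delta^2\kappa^{-1}P_0\beta$ we have
\[
L_{\bar F}(V_0,0)=\delta^2(P\beta,\beta),\qquad P\beta=-2\kappa^{-1}\langle P_0\beta,\nabla d\bar F\rangle .
\]
The pointwise norm of $P$ is bounded independently of $q$. Starting from $T_0=g$, define $(T_{j+1},\beta_{j+1})$ for $0\leq j\leq r$ by
\[
(T_{j+1}+P\beta_{j+1},\,\beta_{j+1})=\big(1-(\delta'/\delta)^2\big)\mathbf g+\bar{\mathbf e}-\eta\,\mathbf r(T_j).
\]
Then $\|T_j-g\|_0\leq Cc+C_q\eta$. So all the $T_j$ are close enough to $g$ if we choose first $c$ small in terms of $K$, and then $\theta$ small in terms of $q$. By induction, $T_j$ and $\beta_j$ are $O_{\bar\lambda}(1)$, and $T_{j+1}-T_j=O_{\bar\lambda}(\eta^j)$. We define $V_1$ and $V_0$ with $T=T_{r+1}$ and $\beta=\beta_{r+1}$.

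Finally, apply Lemma \ref{linear} to each phase in (\ref{Q}), with $U=0$ and $\mathbf h=-\delta^2\mathbf h_\psi$. Let $(V_2,v_2)$ be the real part of the sum of the solutions. Put $V=V_0+V_1+V_2$ and $v=v_1+v_2$. From (\ref{V1}), (\ref{Q}) and the choice of $(T,\beta)$ we get
\[
L_{\bar F}(V,v)+Q(V_1)=\delta^2(\mathbf g+\bar{\mathbf e})-\delta'^2\mathbf g+O_{\lambda'}(\theta\delta^2).
\]
Both $V_0$ and $V_2$ are $O_{\lambda'}(\delta^2/\kappa)=O_{\lambda'}(t\delta/\lambda')$. Hence
\[
V=O_{\lambda'}(\delta/\lambda')=O_{\lambda'}(\kappa t/\lambda'^2),\qquad Q(V)-Q(V_1)=O_{\lambda'}(t\delta^2).
\]
The first of these estimates gives (\ref{s1}) and (\ref{s2}) for $F'=F+V$. If $m\geq2q$, then $\eta^m\leq\theta^2$. Since $\kappa/\lambda=\delta/\theta$, (\ref{moll}) yields
\[
[L_F(V,v)-L_{\bar F}(V,v)]_{m,\lambda'}+\delta^2[\mathbf e-\bar{\mathbf e}]_{m,\lambda'}\leq C_{q,m}\,\theta\delta^2(1+b_m+e_m).
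\]
Putting these estimates in (\ref{update}), we arrive at
\[
\delta'^2e_m'=[\mathbf d'-\delta'^2\mathbf g]_{m,\lambda'}\leq C_{q,m}\,t\delta^2(1+b_m+e_m).
\]
As $q\geq24$, we have $t\delta^2/\delta'^2=\theta^{1/2}\eta^{-6}\leq\theta^{1/4}$. This gives (\ref{s3}) and proves Lemma \ref{step}.

\vspace{0.2cm}

It remains to iterate. For each $q\geq24$, choose $\theta(q)>0$ so small that, for all $\theta\leq\theta(q)$, Lemma \ref{step} applies, $\eta^2\leq1/2$, and
\begin{equation}\label{small}
(2+2K)\,C_{q,m}\,\theta^{1/4}\leq c\qquad\text{for }m\leq2q+2 .
\end{equation}
We say that $(F,f,\lambda,\theta)$ is {\em $q$-good} if $\theta\leq\theta(q)$, $b_{2q}\leq2K$ and $e_{2q}\leq c$. If $\theta_*\leq\theta(24)$, the given data are $24$-good. We apply Lemma \ref{step} repeatedly. After each step we increase $q$ by one if the new data are $(q+1)$-good, and otherwise we leave it unchanged. Denote the successive data by $(F_j,f_j,\lambda_j,\theta_j)$ and the successive values of $q$ by $q_j$, so that $\theta_j=\theta^{(5/4)^j}$.

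Let us check that the process never stops. By (\ref{s1}) and (\ref{small}),
\begin{equation}\label{incr}
\|F_{j+1}-F_j\|_m\leq\kappa\,\theta_j^{1/4}\lambda_{j+1}^{m-2}\qquad\text{for }m\leq2q_j+2 .
\end{equation}
If $\theta_*$ is small, then $\sum_j\theta_j^{1/4}\leq2\theta^{1/4}$ is as small as we wish. The cases $m\leq2$ of (\ref{incr}) then show that every $F_j$ satisfies (a) with $2K$ and has $b_0\leq K+1/2$. So Lemma \ref{step} applies, and (\ref{s2}), (\ref{s3}) and (\ref{small}) show that it turns $q$-good data into $q$-good data.

Suppose that $q_j=q$ for all large $j$. Then (\ref{s2}) would give $b_{2q+2}\leq2K$ for large $j$, and (\ref{s3}) would give $e_{2q+2}\rightarrow0$. The data would become $(q+1)$-good, a contradiction. Hence $q_j\rightarrow\infty$. Since $|\log\theta_j|$ grows geometrically, it follows that
\[
\log\lambda_{j+1}=\log\lambda+\sum_{i\leq j}\frac{2}{q_i}\,|\log\theta_i|=o(|\log\theta_j|).
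\]
Thus the right side of (\ref{incr}) is summable for every $m$. So $F_j$ converges in $C^\infty$ to a map $F_\infty$, which satisfies the two stated bounds. The defects tend to zero uniformly. Therefore $g_{F_\infty}=g$, and $F_\infty^*\alpha$ has zero integral on every closed curve, that is, $F_\infty$ is exact.
\end{proof}

\begin{corollary}\label{cor}
Every closed Riemannian surface has a smooth isometric isotropic embedding in $\C^3$, and a smooth horizontal isometric embedding in the Heisenberg group $\C^3\times\R$. In neither statement can $\C^3$ be replaced by $\C^2$. Moreover, for every $n\geq2$,
\[
\left\lceil\frac{n^2+3n-2}{4}\right\rceil\leq N(n)\leq\left\lceil\frac{n^2+7n+2}{4}\right\rceil ,
\]
and the same bounds hold for horizontal isometric embeddings in $\C^N\times\R$.
\end{corollary}

\begin{proof}
Since $n^2+7n+2\geq8n$, Subsection \ref{examples} provides a strictly short exact embedding in both cases of (\ref{dims}). Theorem \ref{main} then gives an exact isometric embedding, which is isotropic and lifts to a horizontal one. Conversely, a horizontal isometric immersion projects to an isometric isotropic immersion. So all the lower bounds follow from Proposition \ref{lower}.
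\end{proof}

\end{document}
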